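\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\Far}{Far}
\DeclareMathOperator{\cost}{cost}
\newcommand{\fvst}{\textsc{FVST}}
\newcommand{\vc}{\textsc{Vertex Cover}}

\begin{document}

\title[Reducing FVST to vertex cover]{Approximating feedback vertex set in tournaments\\ by reduction to vertex cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\sloppy

\begin{abstract}
We show that every $(2-\eps)$-approximation algorithm for weighted \vc{} yields a $(2-\Omega(\eps))$-approximation algorithm for weighted Feedback Vertex Set in tournaments (\fvst). Here $\eps$ may depend on the number $n$ of vertices, and the reduction is deterministic and takes polynomial time. The converse reduction is classical, so the two problems can be approximated below $2$ by the same margin, up to a constant factor. We use this to give a deterministic polynomial-time algorithm for \fvst{} with ratio $2-\Omega(\sqrt{\log\log n/\log n})$. This improves on the ratio $7/3$ of Aprile, Drescher, Fiorini, and Huynh, and on the ratio $2$ of Lokshtanov \emph{et al.} and of Modak and Saurabh.
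\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a tournament with weights $w:V(T)\to\Q_{\geq 0}$. A set of vertices is \emph{transitive} if it induces an acyclic subtournament, or equivalently, if it contains no directed triangle. The complement of a transitive set is a \emph{feedback vertex set}. In the \fvst{} problem we seek a feedback vertex set $X$ minimizing $w(X):=\sum_{v\in X}w_v$. We write $\OPT(T,w)$ for the minimum. Throughout, $n\geq 3$ is the number of vertices.

The problem is at least as hard to approximate as \vc{}~\cite{Speckenmeyer}. By a recent preprint~\cite{OpenAI}, every constant ratio below $2$ is therefore NP-hard to achieve. For \vc{} one can nevertheless go below $2$ by a margin that tends to zero slowly with $n$. This paper shows that, up to a constant factor, any such margin carries over to \fvst.

\subsection*{State of the Art}

Cai, Deng, and Zang~\cite{CDZ} obtained the ratio $5/2$ for \fvst, and Mnich, Vassilevska Williams, and V\'egh~\cite{MWV} lowered it to $7/3$. Aprile, Drescher, Fiorini, and Huynh~\cite{ADFH} reached $7/3$ with a simpler algorithm, which rounds the first level of the Sherali-Adams hierarchy. Their paper is our starting point.

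Lokshtanov \emph{et al.}~\cite{LMMPPS} gave a randomized $2$-approximation algorithm. Deterministic algorithms caught up in 2026. Ghorbani and Mnich~\cite{GM} achieved $9/4$. Li and Wu~\cite{LW}, and independently Ghorbani and Mnich (see~\cite{MS}), achieved $2+\eps$ for each fixed $\eps>0$. Finally, Modak and Saurabh~\cite{MS} achieved $2$.

For \vc, Karakostas~\cite{Karakostas} derived the ratio $2-\Omega(1/\sqrt{\log n})$ from the structure theorem of Arora, Rao, and Vazirani~\cite{ARV}.

\subsection*{Our Contribution}

Our main theorem reduces \fvst{} to \vc. It makes no assumption on how the vertex covers are found.

\begin{theorem}\label{thm:main}
Let $(T,w)$ be a weighted tournament on $n$ vertices, let $\eps\in(0,1]$ be rational, and let $b$ be the encoding length of $(T,w,\eps)$. Suppose that an oracle returns, for any graph whose vertex set is contained in $V(T)$, a vertex cover that is $(2-\eps)$-approximate with respect to $w$. Then a feedback vertex set $X$ with
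\[
w(X)\leq(2-10^{-7}\eps)\OPT(T,w)
\]
can be found deterministically, with $b^{O(1)}$ oracle calls and in additional time $(\eps^{-1}\log n)^{O(1/\eps)}\,b^{O(1)}$.
\end{theorem}

The time bound is polynomial whenever $\eps=\Omega(\log\log n/\log n)$. We implement the oracle by a deterministic and sharper variant of Karakostas' algorithm, for which we give a complete proof. This leads to the following ratio.

\begin{theorem}\label{thm:ratio}
There is a constant $c>0$ such that weighted \fvst{} has a deterministic polynomial-time algorithm with approximation ratio $2-c\sqrt{\log\log n/\log n}$.
\end{theorem}

Moreover, any further progress on one of the two problems is progress on the other. In the next statement, algorithms are deterministic, handle weighted instances with at most $n$ vertices, and run in time polynomial in $n$ and the size of the weights.

\begin{corollary}\label{cor:equiv}
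Let $\eps(n)\in\Q\cap(0,1]$ be computable in time polynomial in $n$. If \vc{} can be approximated within $2-\eps(n)$, then \fvst{} can be approximated within $2-10^{-7}\eps(n)$. If \fvst{} can be approximated within $2-\eps(n)$, then \vc{} can be approximated within $2-\eps(2n)$.
\end{corollary}

The core of the reduction is Algorithm~\ref{alg:round}. Its input is a point $y$ of a convex relaxation, in which $y_v$ plays the role of the probability that $v$ is kept. It either rounds $y$, or returns a \emph{cut} that separates $y$ from all integral solutions. We run it inside the ellipsoid method.

\begin{algorithm}[ht]\caption{\textsc{Round}$(T,w,\eps,y)$}\label{alg:round}
\begin{algorithmic}[1]
\REQUIRE A weighted tournament $(T,w)$, a rational $\eps\in(0,1]$, and a feasible point $y$
\ENSURE A cut, or a transitive set $I$ with $w(V(T)\setminus I)\leq(2-10^{-7}\eps)\sum_v w_v(1-y_v)$
\STATE $\delta\gets 10^{-7}\eps$, \ $\eta\gets 10^{-5}$, \ $P\gets\{v: y_v\geq 7/8\}$
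\STATE $M_0\gets\{v:|2y_v-1|\leq\delta\}$, \ $M_1\gets\{v:\delta<2y_v-1\leq\eta\}$, \ $M_2\gets\{v:2y_v-1>\eta\}$
\STATE $J_0\gets$ a transitive subset of $M_0$, found with the oracle (Lemma~\ref{lem:oracle})
\STATE $J_1\gets$ a transitive subset of $M_1$ (Lemma~\ref{lem:spread})
\STATE $I_2\gets$ a maximum weight transitive subset of $M_2$ (Lemma~\ref{lem:exact})
\IF{one of these three steps found a cut}
\STATE return the cut
\ENDIF
\STATE for $i\in\{0,1\}$, obtain $I_i$ by adding part of $J_i$ to $P$ (Lemma~\ref{lem:merge})
\STATE return the heaviest of $I_0,I_1,I_2$
\end{algorithmic}
\end{algorithm}

\subsection*{Comparison to Previous Work}

The algorithm of~\cite{ADFH} deletes the vertices with $y_v\leq 4/7$. What remains has a very restricted structure, and is handled by a breadth-first layering in the style of~\cite{MWV}. We can only afford to delete vertices with $y_v$ slightly below $1/2$, and what remains may encode a hard instance of \vc.

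Our main step is to isolate this instance. Its edges are arcs that we call \emph{long}. The relaxation says that the two ends of a long arc are rarely kept together. This alone is not enough, since a vertex may lie on many long arcs. We show that all long arcs leaving a vertex are controlled by a single pair of vertices, its \emph{guard}. Consequently, either the graph of long arcs has an independent set of almost half the weight, or there is a cut.

We then perform the layering on the arcs that are not long. Each layer is essentially covered by the triangles through two arcs of a shortest path, an idea also used by Klingelhoefer and Newman~\cite{KN}. Inside the layers we use two dynamic programs. The first is exact and is similar to that of Li and Wu~\cite{LW}. The second is an approximate version of the dynamic program for graphs of bounded mim-width (see~\cite{BV}). We limit its number of states with Haussler's packing lemma, a tool that Modak and Saurabh~\cite{MS} apply to \fvst{} in order to limit branching.

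\subsection*{Paper Outline}

Section~\ref{sec:relaxation} sets up the relaxation. Long arcs and guards are the subject of Section~\ref{sec:long}, and the layering is the subject of Section~\ref{sec:layering}. In Section~\ref{sec:local} we find heavy transitive sets within and across the layers. Section~\ref{sec:vc} implements the oracle, and is not needed for Theorem~\ref{thm:main}. The results above are proved in Section~\ref{sec:algorithm}, and Section~\ref{sec:conclusion} contains some final remarks.

\section{The Relaxation}\label{sec:relaxation}

In this section $\cJ$ is either the family of transitive sets of a tournament on $V$, or the family of independent sets of a simple graph on $V$. Let $\OPT:=\min_{J\in\cJ}w(V\setminus J)$.

Let $\cA$ consist of the nonempty members of $\cJ$ with at most four vertices. For $J\in\cJ$, define $y^J\in\{0,1\}^{\cA}$ by letting $y^J_A=1$ exactly when $A\subseteq J$. Let $\Pi$ be the convex hull of these points. We extend each $y\in\R^{\cA}$ by $y_\varnothing:=1$, and by $y_A:=0$ if $|A|\leq 4$ and $A\notin\cJ$. We call $y$ \emph{feasible} if
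\begin{gather}
\sum_{C\subseteq B}(-1)^{|C|}y_{A\cup C}\geq 0\quad\text{for all disjoint $A,B\subseteq V$ with $|A|+|B|\leq 4$, and}\label{eq:SA}\\
\text{the matrix }(y_{A\cup B})_{|A|,|B|\leq 2}\text{ is positive semidefinite.}\label{eq:PSD}
\end{gather}
These are standard constraints from the hierarchies of Sherali and Adams~\cite{SA} and of Lasserre~\cite{Lasserre}. Every point of $\Pi$ satisfies them.

By~\eqref{eq:SA} and inclusion-exclusion, each set $R$ of at most four vertices has a random subset $J\in\cJ$ with $\Pr[A\subseteq J]=y_A$ for all $A\subseteq R$. We call this the \emph{local distribution} on $R$, and say that the vertices of $J$ are \emph{kept} and the others are \emph{deleted}. Thus
\[
x_v:=1-y_v\qquad\text{and}\qquad x_{uv}:=1-y_u-y_v+y_{uv}
\]
are the probabilities that $v$ is deleted and that both $u$ and $v$ are deleted. Let $\cost(y):=\sum_v w_vx_v$.

A \emph{cut} for $y$ is a rational affine function $\ell$ such that $\ell(y')<\ell(y)$ for all $y'\in\Pi$. A set $I\in\cJ$ is a \emph{$\delta$-rounding} of $y$ if $w(V\setminus I)\leq(2-\delta)\cost(y)$, which is the same as
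\begin{equation}\label{eq:rounding}
w(I)\geq\sum_{v\in V}w_v\,(2y_v-1+\delta x_v).
\end{equation}
The following lemma is the usual round-or-cut argument (see~\cite{CFLP}).

\begin{lemma}\label{lem:ellipsoid}
Let $\delta\in(0,1]$ be rational. Suppose that a procedure returns, for each rational feasible $y$, a cut of polynomial encoding length or a $\delta$-rounding. Then polynomially many calls to it, and polynomial additional time, suffice to find $I\in\cJ$ with $w(V\setminus I)\leq(2-\delta)\OPT$.
\end{lemma}

\begin{proof}
We may assume that $w$ is integral and nonzero. Let $q$ be the denominator of $\delta$, and let $\Pi':=\{y'\in\Pi:\cost(y')\leq\OPT+1/(2q)\}$. The integral points $y^J$ with $J\in\cA\cup\{\varnothing\}$ are affinely independent, so $\Pi$ has volume at least $1/|\cA|!$. Shrinking $\Pi$ towards an optimal vertex by the factor $1/(2q\,w(V))$ gives a subset of $\Pi'$. Hence $\Pi'$ has volume at least $\nu:=(2q\,w(V))^{-|\cA|}/|\cA|!$.

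Run the central-cut ellipsoid method~\cite[Theorem~3.2.1]{GLS}, starting from a ball around the unit cube, until the volume is below $\nu$. This takes polynomially many steps. If the current center $y$ is infeasible, then a violated inequality~\eqref{eq:SA}, or symmetric Gaussian elimination on the matrix in~\eqref{eq:PSD}, gives a cut. Otherwise call the procedure. If it returns a cut, use the cut. If it returns a set $I$, record $I$ and use the halfspace $\{y':\cost(y')\leq\cost(y)\}$.

Suppose that every recorded set has $w(V\setminus I)>(2-\delta)\OPT$. Then $w(V\setminus I)\geq(2-\delta)\OPT+1/q$, so the corresponding center has $\cost(y)\geq\OPT+1/(2q)$. Thus every halfspace used contains $\Pi'$. So does the last ellipsoid, which contradicts the bound on its volume. We output the heaviest recorded set.
\end{proof}

\section{Diagonals and Long Arcs}\label{sec:long}

In Sections~\ref{sec:long} to~\ref{sec:local} we fix $(T,w)$, a rational feasible point $y$ for the transitive sets of $T$, and a rational $\delta$ with $0<\delta\leq 1/100$. We write $u\to v$ if $(u,v)$ is an arc, and \emph{triangle} means directed triangle. Let
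\[
U:=\{v\in V(T):y_v\geq(1-\delta)/2\}.
\]
For distinct $u,v\in U$ we have
\begin{equation}\label{eq:xy}
x_{uv}\leq y_{uv}+\delta.
\end{equation}
For $t>0$, a set $S$ is \emph{$t$-spread} if $y_{uv}\geq t$ for all distinct $u,v\in S$. Two arcs \emph{conflict} if their ends together do not form a transitive set.

\begin{lemma}\label{lem:conflict}
If $S$ is $t$-spread, then $T[S]$ has at most $1/t$ pairwise conflicting arcs.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_k$ be such arcs, viewed as pairs of vertices. Then $y_{e_i\cup e_j}=0$ for $i\neq j$. Apply~\eqref{eq:PSD} to the vector with entry $1$ at $\varnothing$, entry $-1$ at each $e_i$, and $0$ elsewhere. This gives $0\leq 1-\sum_i y_{e_i}\leq 1-kt$.
\end{proof}

For $v\in U$, let $\Far(v):=\{z\in U\setminus\{v\}:y_{vz}<1/8\}$.

\begin{lemma}\label{lem:far}
For every $v\in U$, the set $\Far(v)$ is transitive.
\end{lemma}

\begin{proof}
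Suppose that $z_1z_2z_3$ is a triangle in $\Far(v)$, and consider the local distribution on $\{v,z_1,z_2,z_3\}$. At most two of the $z_i$ are ever kept. Counting them on the event that $v$ is deleted gives $\sum_i(y_{z_i}-y_{vz_i})\leq 2x_v\leq 1+\delta$. But the left side exceeds $9/8-3\delta/2>1+\delta$.
\end{proof}

For an arc $(v,u)$ of $T[U]$, let $D(v,u):=\{z\in U:u\to z\to v\}$ be the set of vertices of $U$ that form a triangle with it. In the terminology of~\cite{ADFH}, any two distinct vertices $a,b\in D(v,u)$ form a \emph{diagonal}. If $u$ and $v$ are kept, then $a$ and $b$ are deleted. Hence
\begin{equation}\label{eq:diagonal}
y_{uv}\leq x_{ab}.
\end{equation}

Let $\delta\leq t\leq 1/100$. An arc $(v,u)$ of $T[U]$ is \emph{$t$-long} if $D(v,u)\setminus\Far(u)$ is not $t$-spread, and \emph{$t$-short} otherwise. So a $t$-long arc has a \emph{witness}, namely a pair of distinct vertices $a,b\in D(v,u)\setminus\Far(u)$ with $y_{ab}<t$. By~\eqref{eq:xy} and~\eqref{eq:diagonal}, the arc and its witness satisfy
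\begin{equation}\label{eq:long}
x_{ab}<2t,\qquad y_{uv}<2t,\qquad x_{uv}<3t.
\end{equation}
In particular, $u\in\Far(v)$ and $v\in\Far(u)$.

The next lemma is the key to the reduction.

\begin{lemma}\label{lem:guard}
Suppose that some $t$-long arc leaves $v$. Then we can find in polynomial time distinct vertices $a_v,b_v$ such that $x_{a_vb_v}<2t$, and $a_v,b_v\in D(v,u)$ for \emph{every} $t$-long arc $(v,u)$.
\end{lemma}

\begin{proof}
The heads of the $t$-long arcs leaving $v$ lie in $\Far(v)$, so they form a transitive set by Lemma~\ref{lem:far}. Let $u^*$ be the sink of this set, and let $a_v,b_v$ be a witness of $(v,u^*)$. Then $x_{a_vb_v}<2t$ by~\eqref{eq:long}.

Let $u\neq u^*$ be another head and let $z\in\{a_v,b_v\}$. We have $u\to u^*\to z\to v$, and in particular $z\neq u$. Suppose that $z\to u$. Then $uu^*z$ is a triangle. Consider the local distribution on $\{v,u,u^*,z\}$. If $u^*$ and $z$ are kept, then $u$ is deleted, so either both $v$ and $u^*$ are kept or both $v$ and $u$ are deleted. By~\eqref{eq:long},
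\[
y_{u^*z}\leq y_{vu^*}+x_{vu}<5t<1/8.
\]
This contradicts $z\notin\Far(u^*)$. Therefore $u\to z\to v$, that is, $z\in D(v,u)$.
\end{proof}

We call $\{a_v,b_v\}$ the \emph{guard} of $v$. For a graph $G$, let $\alpha_w(G)$ be the maximum weight of an independent set.

\begin{lemma}\label{lem:cut}
Let $G$ be a graph on a set $S\subseteq U$, each of whose edges joins the ends of a $t$-long arc. We can write down in polynomial time an affine function that is a cut for $y$ whenever $\alpha_w(G)<(1/2-3t)\,w(S)$.
\end{lemma}

\begin{proof}
Let $S^*$ be the set of vertices of $S$ that have a guard, and define
\[
\ell(y'):=\sum_{v\in S}w_v\,y'_v-\sum_{v\in S^*}w_v\,(1-y'_{a_v}-y'_{b_v}+y'_{a_vb_v}).
\]
Let $J$ be a transitive set. Obtain $J'$ from $J\cap S$ by removing each vertex of $S^*$ whose guard is disjoint from $J$. Then $w(J')\geq\ell(y^J)$. If $J'$ contained both ends of a $t$-long arc $(v,u)$, then $J$ would also contain $a_v$ or $b_v$, and hence a triangle by Lemma~\ref{lem:guard}. So $J'$ is independent in $G$. It follows that $\ell\leq\alpha_w(G)$ on $\Pi$. On the other hand,
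\[
\ell(y)\geq\Big(\frac{1-\delta}{2}-2t\Big)w(S)\geq\Big(\frac12-3t\Big)w(S).\qedhere
\]
\end{proof}

We end this section by showing that the vertices of $P:=\{v:y_v\geq 7/8\}$ can be added to a transitive set at a small price.

\begin{lemma}\label{lem:merge}
Given a transitive set $J\subseteq U\setminus P$, we can find in polynomial time a transitive set of weight at least $w(P)+w(J)/2$.
\end{lemma}

\begin{proof}
Every triangle $abc$ has $x_a+x_b+x_c\geq 1$. Since $1/4+(1+\delta)/2<1$, no triangle of $T[U]$ has two or more vertices in $P$. So $P$ is transitive, and the in-neighbors in $P$ of a vertex $v\in J$ form an initial segment of $P$. Let $s(v)$ be the length of this segment.

For $u,v\in J$, write $u\prec v$ if $u\to v$ and $s(u)>s(v)$. This is a strict partial order, and two vertices of $J$ are comparable exactly when they form a triangle with some $p\in P$. In that case $y_{uv}\leq x_p\leq 1/8$. If $u\prec v\prec z$, then the probability that at least one of $u,v,z$ is kept would be at least
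\[
y_u+y_v+y_z-y_{uv}-y_{vz}-y_{uz}\geq 3(1-\delta)/2-3/8>1.
\]
Hence the minimal elements of $J$ form an antichain, and so do the other elements. Add the heavier of these two antichains to $P$.
\end{proof}

\section{The Layering Procedure}\label{sec:layering}

We now run a breadth-first search that ignores the long arcs. We use the following fact: every nonempty set $X\subseteq V(T)$ has a vertex whose in-neighbors in $X$ weigh at most $w(X)/2$. Indeed, the $w$-weighted sum of these weights is $\sum_{\{u,v\}\subseteq X}w_uw_v\leq w(X)^2/2$. The same holds for out-neighbors.

\begin{lemma}\label{lem:layers}
Let $\delta\leq t\leq 1/100$ and $S\subseteq U$. We can find in polynomial time disjoint sets $Y_1,\dots,Y_m\subseteq S$ such that
\begin{enumerate}
\item $w(Y_1\cup\dots\cup Y_m)\geq w(S)/40$,
\item each $Y_i$ is transitive or $t$-spread, and
\item for $i<j$, every arc from $Y_j$ to $Y_i$ is $t$-long.
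\end{enumerate}
\end{lemma}

\begin{proof}
Let $T_0$ be the digraph on $S$ formed by the $t$-short arcs. Order its strong components so that all arcs of $T_0$ between them go forward. It suffices to treat each component $C$ separately and to concatenate the resulting sequences.

Choose $r\in C$ whose in-neighbors in $T[C]$ weigh at most $w(C)/2$. Let $L_i$ be the set of vertices whose shortest path to $r$ in $T_0[C]$ has length $i$. If $j\geq i+2$, then every arc of $T$ from $L_j$ to $L_i$ is $t$-long. Since $w(L_1)\leq w(C)/2$, one of the two sequences
\[
L_0,L_2,L_4,\dots\qquad\text{and}\qquad L_3,L_5,L_7,\dots
\]
has total weight at least $w(C)/4$. So it is enough to find in each nonempty layer $L_i$ with $i\neq 1$ a transitive or $t$-spread subset of weight at least $w(L_i)/10$. This is trivial for $L_0=\{r\}$.

Let $i\geq 2$. Choose $v\in L_i$ such that $Z:=\{v\}\cup\{z\in L_i:z\to v\}$ has weight at least $w(L_i)/2$. There are $t$-short arcs $(v,u)$ and $(u,u')$ with $u\in L_{i-1}$ and $u'\in L_{i-2}$. Consider $z\in Z\setminus\{v\}$. If $u\to z$, then $z\in D(v,u)$. If $z\to u$ and $u'\to z$, then $z\in D(u,u')$. Otherwise $z\to u'$. This arc is $t$-long, so $z\in\Far(u')$. Hence $Z$ is covered by the five sets
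\[
\{v\},\qquad\Far(u),\qquad\Far(u'),\qquad D(v,u)\setminus\Far(u),\qquad D(u,u')\setminus\Far(u').
\]
The first three are transitive, by Lemma~\ref{lem:far}. The last two are $t$-spread, because $(v,u)$ and $(u,u')$ are $t$-short. One of the five meets $Z$ in weight at least $w(L_i)/10$.
\end{proof}

\section{Local Solutions}\label{sec:local}

We first handle $t$-spread sets for constant $t$, then $\delta$-spread sets, and finally arbitrary subsets of $U$. Running times in this section omit factors polynomial in the size of the input.

\begin{lemma}\label{lem:exact}
Let $0<t\leq 1$ and let $S$ be $t$-spread. In time $n^{O(1/t)}$ we can find a cut for $y$ or a transitive set $I\subseteq S$ with $w(I)\geq\sum_{v\in S}w_vy_v$.
\end{lemma}

\begin{proof}
For a transitive set $A\subseteq S$, let $S_A:=\{z\in S:a\to z\text{ for all }a\in A\}$. We claim that there are only $n^{O(1/t)}$ distinct sets $S_A$. Let $A\neq\varnothing$ be such that no proper subset of $A$ defines the same set, and let $z$ be the sink of $A$. For each $a\in A\setminus\{z\}$ choose $a'\in S_{A\setminus\{a\}}\setminus S_A$. Since $a\to z\to a'$, we have $a'\neq a$, and so $a'\to a$. If $a,b\in A\setminus\{z\}$ and $a\to b$, then $aba'$ is a triangle. Thus the arcs $(a',a)$ pairwise conflict, and $|A|\leq 1+1/t$ by Lemma~\ref{lem:conflict}. The claim follows.

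Let $f(X)$ be the maximum weight of a transitive subset of $X$. Then $f(\varnothing)=0$. If $S_A\neq\varnothing$, then choosing the source of the subset gives
\[
f(S_A)=\max_{v\in S_A}\big(w_v+f(S_{A\cup\{v\}})\big),
\]
where each $A\cup\{v\}$ is transitive. Evaluating this recursion once per distinct set, we find a maximum weight transitive subset $I$ of $S=S_\varnothing$. If $w(I)<\sum_{v\in S}w_vy_v$, then $y'\mapsto\sum_{v\in S}w_vy'_v$ is a cut.
\end{proof}

For $t=\delta$ this is too slow, since $\delta$ tends to zero. We get around this with a lemma about graphs. Let $G$ be a graph with a linear order on its vertices. We say that $G$ has \emph{width at most $K$} if no initial segment $L$ admits vertices $u_1,\dots,u_{K+1}\in L$ and $v_1,\dots,v_{K+1}\notin L$ such that $u_iv_j$ is an edge exactly when $i=j$.

We need Haussler's packing lemma~\cite{Haussler}. It says that if a family of subsets of a finite probability space has VC-dimension at most $d$, and the symmetric difference of any two members has measure greater than $\gamma\in(0,1]$, then the family has at most $e(d+1)(2e/\gamma)^d$ members.

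\begin{lemma}\label{lem:width}
Let $G$ be an ordered, weighted graph with at most $n$ vertices and width at most $K$, where $K\geq 1$ is an integer. In time $(K\log n)^{O(K)}$ we can find an independent set of weight at least $\alpha_w(G)-w(V(G))/10$.
\end{lemma}

\begin{proof}
Halve the order recursively. This gives a binary tree of intervals, of height at most $h:=\lceil\log_2n\rceil$, whose leaves are single vertices. Write $N(X)$ for the set of vertices with a neighbor in $X$. For an interval $A$ of the tree, let
\[
\cF_A:=\{N(X)\cap A:X\subseteq V(G)\setminus A\}.
\]
There are no $2K+1$ pairs $(z_i,a_i)$ with $z_i\notin A$ and $a_i\in A$ such that $z_ia_j$ is an edge exactly when $i=j$, because $K+1$ of the $z_i$ would lie on the same side of $A$. This has two consequences. By taking $X$ minimal, every member of $\cF_A$ arises from a set $X$ with $|X|\leq 2K$. By looking at the singletons of a shattered set, $\cF_A$ has VC-dimension at most $2K$.

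\medskip
\noindent\emph{Step 1: a net for $\cF_A$.}
Let $\gamma:=1/(20Kh)$. The \emph{distance} between two sets is the weight of their symmetric difference. A subfamily of $\cF_A$ is \emph{separated} if any two of its members are at distance greater than $\gamma w(A)$. By the packing lemma, separated families have $(K\log n)^{O(K)}$ members. (If $w(A)=0$, they have at most one.)

Start from $\cN^0:=\{\varnothing\}$, and choose $\cN^{i+1}$ greedily as a maximal separated subfamily of
\[
\cN^i\cup\{F\cup(N(\{z\})\cap A):F\in\cN^i,\ z\in V(G)\setminus A\}.
\]
By induction on $i$, each set $N(X)\cap A$ with $X\subseteq V(G)\setminus A$ and $|X|\leq i$ is within distance $i\gamma w(A)$ of a member of $\cN^i$. So every member of $\cF_A$ is within distance $w(A)/(10h)$ of a member of $\cN_A:=\cN^{2K}$.

\medskip
\noindent\emph{Step 2: the table.}
For each interval $A$, of height $j$ say, and each $F\in\cN_A$, we compute an independent set $I(A,F)\subseteq A\setminus F$ with
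\begin{equation}\label{eq:table}
w(I(A,F))\geq\alpha_w(G[A\setminus F])-\frac{j\,w(A)}{10h}.
\end{equation}
At the root, where $F=\varnothing$, this proves the lemma. At a leaf we take $A\setminus F$. Now let $A$ have children $A_1$ and $A_2$. For each pair $(F_1',F_2')\in\cN_{A_1}\times\cN_{A_2}$, the set $(I(A_1,F_1')\cup I(A_2,F_2'))\setminus F$ induces a bipartite graph, in which we compute a maximum weight independent set. Let $I(A,F)$ be the heaviest set found.

To verify~\eqref{eq:table}, let $J$ be a maximum weight independent subset of $A\setminus F$. Define
\[
F_2:=(F\cup N(J\cap A_1))\cap A_2\qquad\text{and}\qquad F_1:=(F\cup N(A_2\setminus F_2))\cap A_1.
\]
Then $F_i\in\cF_{A_i}$, the set $J$ avoids $F_1\cup F_2$, and no edge joins $A_1\setminus F_1$ to $A_2\setminus F_2$. Choose $F_i'\in\cN_{A_i}$ within distance $w(A_i)/(10h)$ of $F_i$. By induction,
\begin{align*}
w(I(A_i,F_i')\setminus F_i)&\geq w(J\cap A_i)-w(F_i'\setminus F_i)-\frac{(j-1)w(A_i)}{10h}-w(F_i\setminus F_i')\\
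&\geq w(J\cap A_i)-\frac{j\,w(A_i)}{10h}.
\end{align*}
The union of the two sets $I(A_i,F_i')\setminus F_i$ is an independent set of the bipartite graph considered for $(F_1',F_2')$. This gives~\eqref{eq:table}.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $S\subseteq U$ be $\delta$-spread. In time $(\delta^{-1}\log n)^{O(1/\delta)}$ we can find a cut for $y$ or a transitive subset of $S$ of weight at least $w(S)/360$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:layers} with $t:=1/100$, and then Lemma~\ref{lem:exact} to each $Y_i$ that is not transitive. Since $y_v\geq 1/3$ on $U$, we obtain a cut or transitive sets $Y_i'\subseteq Y_i$ whose union $S'$ has weight at least $w(S)/120$.

Order $S'$ by listing $Y_1',Y_2',\dots$, each from its source to its sink. Let $G$ be the graph on $S'$ whose edges are the backward arcs. All of these arcs are $t$-long, and every independent set of $G$ is transitive.

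The width of $G$ is at most $\lfloor 1/\delta\rfloor$. Indeed, let $u_i,v_i$ be as in the definition of width. For $i\neq j$ we have the directed cycle $u_i\to v_j\to u_j\to v_i\to u_i$. So the arcs $(v_i,u_i)$ pairwise conflict, and by Lemma~\ref{lem:conflict} there are at most $1/\delta$ of them.

Let $I$ be the independent set given by Lemma~\ref{lem:width}. If $w(I)\geq w(S')/3$, we return $I$. Otherwise $\alpha_w(G)<(1/3+1/10)\,w(S')\leq(1/2-3t)\,w(S')$, and Lemma~\ref{lem:cut} gives a cut.
\end{proof}

The oracle is used only in the next lemma.

\begin{lemma}\label{lem:oracle}
Suppose that we have the oracle of Theorem~\ref{thm:main} and that $\delta\leq\eps/24$. Let $S\subseteq U$. With one oracle call and in time $(\delta^{-1}\log n)^{O(1/\delta)}$, we can find a cut for $y$ or a transitive subset of $S$ of weight at least $\eps\,w(S)/57600$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:layers} with $t:=\delta$, and let $S':=Y_1\cup\dots\cup Y_m$. Let $G$ be the graph on $S'$ whose edges are the arcs from $Y_j$ to $Y_i$ with $i<j$. These arcs are $\delta$-long. Call the oracle on $G$, and let $I$ be the complement in $S'$ of the vertex cover that it returns.

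If $w(I)<\eps\,w(S')/4$, then every vertex cover of $G$ weighs more than
\[
\frac{1-\eps/4}{2-\eps}\,w(S')\geq\Big(\frac12+\frac{\eps}{8}\Big)w(S').
\]
Hence $\alpha_w(G)<(1/2-3\delta)\,w(S')$, and Lemma~\ref{lem:cut} gives a cut.

Otherwise $w(I)\geq\eps\,w(S)/160$. Each set $I\cap Y_i$ is transitive or $\delta$-spread. By Lemma~\ref{lem:spread}, we find a cut or, for each $i$, a transitive subset of $I\cap Y_i$ of weight at least $w(I\cap Y_i)/360$. Since $I$ is independent in $G$, all arcs between these subsets go forward. So their union is transitive.
\end{proof}

\section{The Vertex Cover Subroutine}\label{sec:vc}

This section follows the plan of Karakostas~\cite{Karakostas}, who finds an independent set of constant density among the vertices of value close to $1/2$. A density of $(\log n)^{-2/5}$ is enough, and this lets us round with a growing threshold, as in~\cite{KMS,Halperin,ACC}. The analysis is the chaining argument of~\cite{ARV,Lee}, in an averaged form close to the one in the notes of Barak and Steurer~\cite{BS}.

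We use three standard facts, in which $g$ is uniform in $\{-1,1\}^d$.
\begin{enumerate}
\item[(P1)] For $a\in\R^d$ we have $\Pr[|\langle g,a\rangle|\geq\|a\|/2]\geq 3/16$. This follows from the Paley-Zygmund inequality, and needs only $4$-wise independent signs.
\item[(P2)] If $a_1,\dots,a_n\in\R^d$ have norm at most $\lambda$, then $\E\max_i\langle g,a_i\rangle\leq\lambda\sqrt{2\ln n}$.
\item[(P3)] (Talagrand~\cite{Talagrand}.) There is an absolute constant $C$ such that every convex $\lambda$-Lipschitz function $f:\R^d\to\R$ satisfies $\E\exp\big((f(g)-\E f)^2/(C\lambda^2)\big)\leq 2$.
\end{enumerate}
Fix a rational $\beta\in(0,1/16]$ with $10C\beta\leq 64^{-2}$, and let $c_0:=\beta/33$.

\begin{lemma}\label{lem:geometry}
Let $G$ be a weighted graph with at most $n$ vertices, and let $m$ be an integer with $1\leq m\leq\ln n$. Suppose that we are given the rational Gram matrix of unit vectors $(s_v)_{v\in V(G)}$ such that squared distances among the vectors $\pm s_v$ satisfy the triangle inequality, and
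\[
\|s_u+s_v\|^2\leq\Delta:=c_0\sqrt{m/\ln n}\qquad\text{for every edge }uv.
\]
Then we can find an independent set of weight at least $e^{-4m}w(V(G))$ deterministically, in time polynomial in $n$ and the size of the input.
\end{lemma}

\begin{proof}
We may assume that $w(V(G))=1$.

\medskip
\noindent\emph{Step 1: reducing the dimension.}
We construct vectors $\phi_v\in\R^d$, where $8\ln n\leq d=O(\log n)$, such that
\begin{enumerate}
\item[(a)] at least $d/8$ coordinates of each $\phi_v$ have absolute value at least $1/(4\sqrt d)$, and
\item[(b)] $\|\phi_u\pm\phi_v\|^2\leq\|s_u\pm s_v\|^2+\beta$ for all $u,v$, with the same sign on both sides.
\end{enumerate}
Take a rational $LDL^{\top}$ factorization of the Gram matrix, and round the square root of each entry of $D$ down to a rational, losing at most a factor $2$. This gives rational vectors $a_v$ with $\|a_v\|\geq 1/2$ and $\|a_u\pm a_v\|\leq\|s_u\pm s_v\|$. Let $\xi$ range over a polynomial-size space of $4$-wise independent sign vectors~\cite{ABI}, and let $\psi_v(\xi)$ be the point of $[-1,1]$ nearest to $\langle\xi,a_v\rangle$. By (P1), $|\psi_v|\geq 1/4$ with probability at least $3/16$. Truncation is odd and $1$-Lipschitz, so $\E(\psi_u\pm\psi_v)^2\leq\|s_u\pm s_v\|^2$.

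The indicators of $|\psi_v|\geq 1/4$ and the functions $(\psi_u\pm\psi_v)^2$ are $O(n^2)$ functions with values in $[0,4]$. By Hoeffding's inequality, there are $d=O(\log n)$ samples $\xi_1,\dots,\xi_d$, with $d\geq 8\ln n$, on which each of them has average within $\beta$ of its mean. The method of conditional probabilities~\cite{Raghavan} finds such samples in polynomial time. Put $\phi_v:=d^{-1/2}(\psi_v(\xi_1),\dots,\psi_v(\xi_d))$.

\medskip
\noindent\emph{Step 2: the algorithm.}
Let $\sigma:=\sqrt m/32$. For each of the $n^{O(1)}$ vectors $g\in\{-1,1\}^d$, let $S_g:=\{v:\langle g,\phi_v\rangle\geq\sigma\}$. Greedily assign values $\mu_g(uv)\geq 0$ to the edges of $G[S_g]$, so that $\sum_v\mu_g(uv)\leq w_u$ for every $u$, with equality for at least one end of each edge. The vertices of $S_g$ at which the inequality is strict form an independent set $I_g$. We output the heaviest $I_g$. Suppose for a contradiction that $w(I_g)<e^{-4m}$ for all $g$.

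Fix $v$. By (a), we can partition the coordinates into $m$ blocks, each containing at least $\lfloor d/(8m)\rfloor\geq d/(16m)$ of the large coordinates of $\phi_v$. On each block $\phi_v$ has norm at least $1/(16\sqrt m)$. By (P1) and symmetry, each block contributes at least $1/(32\sqrt m)$ to $\langle g,\phi_v\rangle$ with probability at least $3/32$, independently of the others. So $\Pr[v\in S_g]\geq(3/32)^m\geq 2e^{-4m}$. It follows that
\[
Z:=\E_g\sum_u\sum_v\mu_g(uv)\geq\E_g\big[w(S_g)-w(I_g)\big]>e^{-4m}.
\]
Draw a triple $(g,u,v)$ with probability $2^{-d}\mu_g(uv)/Z$, and write $\E'$ for expectation under this distribution. Then $uv$ is an edge of $G[S_g]$, and $u$ and $v$ have the same distribution. Moreover,
\begin{equation}\label{eq:density}
\text{each of $(g,u)$ and $(-g,v)$ equals a given pair $(g_0,z)$ with probability at most $e^{4m}2^{-d}w_z$.}
\end{equation}

\medskip
\noindent\emph{Step 3: chaining.}
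Let $k:=\lfloor 32\sqrt{\ln n/m}\rfloor+1$. Then $k\Delta\leq\beta$ and $k\sigma>\sqrt{\ln n}$. For $0\leq j\leq k$ and a non-isolated vertex $u$, define
\[
f_j(u,g):=\max_z\,\langle g,\phi_u-(-1)^j\phi_z\rangle,
\]
where $z$ ranges over the ends of the walks of length exactly $j$ from $u$. Let $\bar f_j(u)$ be the mean of $f_j(u,\cdot)$ on $\{-1,1\}^d$.

For each such $z$, the triangle inequality along the walk, with alternating signs, gives $\|s_u-(-1)^js_z\|^2\leq j\Delta\leq\beta$. By (b), $\|\phi_u-(-1)^j\phi_z\|^2\leq 2\beta$. Hence $f_j(u,\cdot)$ is convex and $\sqrt{2\beta}$-Lipschitz, and (P2) gives $\bar f_k(u)\leq\sqrt{\ln n}$. By (P3),~\eqref{eq:density} and Jensen's inequality,
\[
\E'\big(f_j(u,g)-\bar f_j(u)\big)^2\leq 2C\beta\ln(2e^{4m})\leq 10C\beta m\leq(\sigma/2)^2.
\]
The same bound holds for $f_j(v,-g)-\bar f_j(v)$. Thus both $\E'f_j(u,g)$ and $\E'f_j(v,-g)$ are within $\sigma/2$ of
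\[
\Phi_j:=\E'\bar f_j(u)=\E'\bar f_j(v).
\]

A walk of length $j$ from $v$ to $z$ extends to a walk of length $j+1$ from $u$ to $z$, and
\[
\langle g,\phi_u-(-1)^{j+1}\phi_z\rangle=\langle g,\phi_u+\phi_v\rangle+\langle -g,\phi_v-(-1)^j\phi_z\rangle.
\]
Since $u,v\in S_g$, we get $f_{j+1}(u,g)\geq 2\sigma+f_j(v,-g)$ for $j<k$. Taking expectations gives $\Phi_{j+1}\geq\Phi_j+\sigma$. As $\Phi_0=0$, we conclude that $k\sigma\leq\Phi_k\leq\sqrt{\ln n}$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:vc}
Weighted \vc{} on graphs with at most $n$ vertices has a deterministic polynomial-time $(2-\eps_n)$-approximation algorithm, for a rational $\eps_n=\Theta(\sqrt{\log\log n/\log n})$ that is computable in polynomial time.
\end{lemma}

\begin{proof}
We may assume that $n$ is large, since instances of bounded size can be solved exactly. Let $m:=\lfloor(\ln\ln n)/10\rfloor$, and choose a rational $\eps_n$ with $\Delta/8\leq\eps_n\leq\Delta/4$, where $\Delta$ is as in Lemma~\ref{lem:geometry}. Then $e^{-4m}\geq(\ln n)^{-2/5}\geq 2\eps_n$. By Lemma~\ref{lem:ellipsoid}, it suffices to find an $\eps_n$-rounding of each rational feasible point $y$ for the independent sets of the input graph $G$.

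By~\eqref{eq:PSD}, there are vectors $p_A$ with $\langle p_A,p_B\rangle=y_{A\cup B}$. Let $s_v:=2p_{\{v\}}-p_\varnothing$. Then $\langle s_u,s_v\rangle$ is the expected product of the $\pm1$ indicators of $u$ and $v$ in a local distribution. So the $s_v$ are unit vectors, and the local distributions on three vertices give the triangle inequalities required in Lemma~\ref{lem:geometry}. For an edge $uv$ we have $y_{uv}=0$, and therefore
\[
0\leq\|s_u+s_v\|^2=4(1-y_u-y_v).
\]

Let $V_0:=\{v:|2y_v-1|\leq\eps_n\}$ and $V_+:=\{v:2y_v-1>\eps_n\}$. No edge joins $V_+$ to $V_0\cup V_+$, and the edges inside $V_0$ have $\|s_u+s_v\|^2\leq 4\eps_n\leq\Delta$. Lemma~\ref{lem:geometry} gives an independent set $I\subseteq V_0$ with $w(I)\geq 2\eps_nw(V_0)$. The quantity $2y_v-1+\eps_nx_v$ is at most $1$ on $V_+$, at most $2\eps_n$ on $V_0$, and negative elsewhere. So the independent set $V_+\cup I$ satisfies~\eqref{eq:rounding} with $\delta=\eps_n$.
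\end{proof}

\section{The Algorithm}\label{sec:algorithm}

It remains to check that one of the three sets built by Algorithm~\ref{alg:round} is heavy enough.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta:=10^{-7}\eps$ and $\eta:=10^{-5}$. By Lemma~\ref{lem:ellipsoid}, it suffices to show that Algorithm~\ref{alg:round} returns a cut or a $\delta$-rounding within the stated time.

The sets $M_0,M_1,M_2$ partition $U$, and $P\subseteq M_2$. Since $y_{uv}\geq y_u+y_v-1$, the set $M_1$ is $\delta$-spread and the set $M_2$ is $\eta$-spread. So Lemmas~\ref{lem:oracle}, \ref{lem:spread} and~\ref{lem:exact} apply to $M_0$, $M_1$ and $M_2$, respectively. They give the claimed running time, because $\eta$ is an absolute constant.

Suppose that no cut is found. By these three lemmas and Lemma~\ref{lem:merge}, the transitive sets $I_0,I_1,I_2$ satisfy
\[
w(I_0)\geq w(P)+\frac{\eps\,w(M_0)}{115200},\qquad
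w(I_1)\geq w(P)+\frac{w(M_1)}{720},\qquad
w(I_2)\geq\sum_{v\in M_2}w_vy_v.
\]
The heaviest of them has weight at least $\frac1{32}w(I_0)+\frac1{32}w(I_1)+\frac{15}{16}w(I_2)$. Substitute the three lower bounds, and let $\kappa_v$ be the resulting coefficient of $w_v$. By~\eqref{eq:rounding}, we only need to show that $\kappa_v\geq\rho_v:=2y_v-1+\delta x_v$ for every vertex $v$.
\begin{itemize}
\item If $v\notin U$, then $\rho_v<0=\kappa_v$.
\item If $v\in M_0$, then $\rho_v\leq 2\delta\leq\eps/(32\cdot 115200)=\kappa_v$.
\item If $v\in M_1$, then $\rho_v\leq 2\eta\leq 1/(32\cdot 720)=\kappa_v$.
\item If $v\in M_2\setminus P$, then $x_v>1/8$, so $\kappa_v=\frac{15}{16}y_v\geq y_v-\frac{x_v}{2}=2y_v-1+\frac{x_v}{2}\geq\rho_v$.
\item If $v\in P$, then $\kappa_v=\frac1{16}+\frac{15}{16}y_v\geq y_v=2y_v-1+x_v\geq\rho_v$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
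Use the algorithm of Lemma~\ref{lem:vc} as the oracle in Theorem~\ref{thm:main}. Since $1/\eps_n=O(\sqrt{\log n})$, we have $(\eps_n^{-1}\log n)^{O(1/\eps_n)}=n^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
For the first statement, apply Theorem~\ref{thm:main} with $\eps:=\max(\eps(n),\eps_n)$, using the better of the given algorithm and that of Lemma~\ref{lem:vc}. The running time is polynomial, as in the previous proof.

The second statement is a weighted form of Speckenmeyer's reduction~\cite{Speckenmeyer}. Let $G$ have vertices $v_1,\dots,v_n$. Take the transitive tournament with order $v_1,p_1,v_2,p_2,\dots,v_n,p_n$, reverse the arc between $v_i$ and $v_j$ for each edge $v_iv_j$, and give each $p_i$ the weight $2w(V(G))+1$. A subset of $V(G)$ is a feedback vertex set exactly when it is a vertex cover of $G$, and no solution within a factor $2$ of the optimum contains a vertex $p_i$.
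\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that \fvst{} and \vc{} can be approximated below $2$ by the same margin, up to a constant factor. The graphs given to the oracle have at most $n$ vertices and carry the original weights, so Theorem~\ref{thm:main} also transfers results on unweighted instances and on exponential time. For example, Manurangsi and Trevisan~\cite{MT} approximate \vc{} within $2-\Omega(1/r)$ in time $\exp(n/2^{r^2})\,n^{O(1)}$. For each fixed $r>1$, the same trade-off now holds for unweighted \fvst, with a randomized algorithm.

Our results have two limitations. First, we have not optimized constants, and the exponent of the running time is very large. We do not know whether the factor $10^{-7}$ can be replaced by $1-o(1)$. Second, because we add cuts, our guarantee is relative to $\OPT(T,w)$, while that of~\cite{ADFH} is relative to a fixed linear program. In particular, we do not determine the integrality gap of two rounds of Sherali-Adams, about which Aprile \emph{et al.} ask.

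\end{document}
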